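# Nearly Quadratic Merkle Puzzles for Many Parties

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider non-interactive key exchange among $K$ parties whose only cryptographic resource is a random oracle. For two parties making $n$ queries each, Merkle's puzzles force an eavesdropper to make $\Omega(n^2)$ queries, and no protocol does better. For $K\ge 3$, the best known protocol forces only $n^{K/(K-1)}$ queries. We give a protocol with security $n^{2-o(1)}$ for every $K=n^{o(1)}$. The optimal exponent is therefore $2$ for all such $K$.

Our main tool is an unconditional obfuscator for general circuits in the random oracle model. Obfuscation and evaluation take time nearly linear in $n$, and an adversary making $n^2$ queries can be simulated from black-box access to the circuit. The construction extends to programs that read a secret table of $n$ entries.

## 1 Introduction

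Merkle's puzzles [Mer78] let two strangers agree on a secret key using nothing but a hash function. Their security is only polynomial, but it is unconditional when the hash function is modelled as a random oracle. The protocol can also be run without interaction, with both parties speaking once and at the same time. We ask how much of this security survives when there are more than two parties.

In a *$K$-party non-interactive key exchange* (NIKE), parties numbered $1,\dots,K$ share a random oracle and have no other setup. Each broadcasts one message, chosen without seeing the others. Each then computes a key from the messages, its own private state, and the oracle. The keys should agree, and an eavesdropper who sees the messages should be unable to tell the key of party 1 from a uniform string. The eavesdropper has unlimited computation, but makes at most $q$ classical oracle queries.

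Throughout, $n$ is sufficiently large and $\lambda$ is a security parameter with $\Omega(\log^2 n)\le\lambda\le n/4$. In particular, $\mathrm{poly}(n)\,2^{-\lambda}=2^{-\Omega(\lambda)}$. Oracle answers have $O(\lambda)$ bits.

**Key exchange from a random oracle.** Impagliazzo and Rudich [IR89] showed that every key agreement protocol in this model falls to polynomially many queries. Barak and Mahmoody [BM09] reduced the cost of the attack to $O(n^2)$ against parties making $n$ queries, which settled the two-party case.

Afshar, Couteau, Mahmoody and Sadeghi [ACMS23] began the study of multiparty NIKE with polynomial security. They extended Merkle's protocol to any constant $K$, with security $n^{K/(K-1)}$. This is $n^{3/2}$ for three parties, and the exponent tends to $1$ as $K$ grows.

Quadratic security beyond two parties has so far needed algebraic structure. It was obtained for four parties in Shoup's generic group model [ACMS23], and then from strong Diffie–Hellman and pseudorandom generator assumptions [BCS24]. With only a random oracle, the optimal exponent was known to lie between $K/(K-1)$ and $2$.

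**Our results.** We show that the exponent is $2$.

**Theorem 1 (Key exchange).** *For every $2\le K\le n$ there is a $K$-party NIKE in the random oracle model in which each party runs in time*
$$n\cdot 2^{O\left(\sqrt{\log n\,\log(K\log n)}\right)}\cdot\mathrm{poly}(\lambda).$$
*The parties output the same $\lambda$-bit key except with probability $2^{-\Omega(\lambda)}$. An eavesdropper making $q$ queries distinguishes this key from uniform with advantage $O(q/n^2)+2^{-\Omega(\lambda)}$.*

For $K=n^{o(1)}$ and $\lambda=\lceil\log^2n\rceil$, the honest running time is $T=n^{1+o(1)}$, and constant advantage requires $T^{2-o(1)}$ queries.

| Paper | Parties | Security | Model |
|---|---|---|---|
| [Mer78] | $2$ | $n^2$ | Random oracle |
| [ACMS23] | Constant $K$ | $n^{K/(K-1)}$ | Random oracle |
| [ACMS23] | $4$ | $n^2$ | Generic group |
| [BCS24] | $4$ | $n^2$ | Computational assumptions |
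| This work | Any $K=n^{o(1)}$ | $n^{2-o(1)}$ | Random oracle |

*Figure 1: NIKE protocols with honest cost $n$. Lower-order factors in earlier work are omitted.*

**Optimality.** Suppose two parties make at most $T$ queries each and agree with probability $\rho$. By [BM09], for every $\delta>0$ an eavesdropper finds the key with probability at least $\rho-\delta$ using $O(T^2/\delta^2)$ queries. Letting one party play the roles $2,\dots,K$ gives an $O(K^2T^2)$-query attack on any $K$-party NIKE. So for $K=n^{o(1)}$, Theorem 1 is optimal up to a factor $n^{o(1)}$.

**Beyond key exchange.** We derive Theorem 1 from an obfuscator for the following class of programs.

**Definition 2.** A *table program* computes
$$\Pi(z)=C\big(z,\,G[a_1(z)],\dots,G[a_D(z)]\big),\qquad z\in\{0,1\}^L .$$
Here $C$ is a secret circuit, $G:[n]\to\{0,1\}^v$ is a secret table, and $a_1,\dots,a_D$ are public circuits with values in $[n]$. Its *size* is a bound $S$ on $L$, on $Dv$, and on the total size of these circuits. Its *shape* consists of the $a_j$, the numerical parameters, and the output length.

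Ordinary circuits are the case $D=0$.

**Theorem 3 (Obfuscation).** *There are oracle algorithms $\mathrm{Obf}$ and $\mathrm{Eval}$, running in time*
$$n\cdot 2^{O(\sqrt{\log n\log\log n})}\cdot\mathrm{poly}(S,\lambda),$$
*such that the following hold for table programs $\Pi$ of size $S\le\mathrm{poly}(n)$ and a random oracle $H$.*

1. *For each $z$, $\mathrm{Eval}^H(\mathrm{Obf}^H(\Pi),z)=\Pi(z)$ except with probability $2^{-\Omega(\lambda)}$.*
2. *For each $q\le n^2$ there is a $\mathrm{poly}(n)$-time simulator that outputs a string and then answers oracle queries. It is given only the shape of $\Pi$, and makes at most $4\lambda(14q/n+\lambda)$ calls to $\Pi$. No $q$-query adversary, even one that knows $\Pi$, distinguishes it from $(\mathrm{Obf}^H(\Pi),H)$ with advantage more than $2^{-\Omega(\lambda)}$.*

*If $D=0$, both running times are $n\cdot\mathrm{poly}(S,\lambda)$.*

For example, obfuscate a circuit that outputs a message when given a valid witness for an NP statement. If no witness exists, the simulator learns nothing about the message. This gives witness encryption [GGSW13] with honest cost $n\cdot\mathrm{poly}(S,\lambda)$ and security against $n^2$ queries.

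**Other related work.** General virtual black-box obfuscation is impossible against all polynomial-time adversaries [BGI+01]. Assuming trapdoor permutations, it remains impossible with a random oracle [CKP15]. These results do not exclude a fixed polynomial gap between the honest parties and the adversary.

Wang, Su and Pan [WSP24] construct multiparty NIKE in other fine-grained models, without idealized oracles. Dinur and Hasson [DH21] study Merkle's puzzles for many parties who want pairwise keys. Bouaziz-Ermann [Bou26] obtains nearly quadratic security for two interacting parties against quantum queries.

**Running time.** Our bounds count all honest computation and communication, as well as queries. The polynomial factors in $S$ and $\lambda$ are large, and we have not optimized them. The subpolynomial factor in Theorem 1 comes from a Reed–Muller code and an explicit expander. We do not know whether it can be removed.

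## 2 Overview of Techniques

### 2.1 Key Exchange

If each party samples $n$ points from a domain of size $M$, a point common to all $K$ samples is likely only when $M\lesssim n^{K/(K-1)}$. Two samples still meet when $M=n^2$. We sample from this larger domain, and so obtain only pairwise secrets.

Party 1 prepares $n$ puzzles for each party $i\ge2$. Puzzle number $x$ hides a password $\Phi(0,i,x)$, where $\Phi$ is a secret hash function. Party $i$ solves one puzzle by luck, and the messages reveal its number $x_i$. Party 1 also publishes an obfuscated program that returns $\Phi(1,x_2,\dots,x_K)$ to anyone holding the password for one of the $x_i$. This use of obfuscation follows Boneh and Zhandry [BZ14].

The eavesdropper is computationally unbounded and can run the program about $n$ times. We therefore take $\Phi$ to be roughly $n$-wise independent. Such a function has a long description, which is why we must obfuscate programs with large tables.

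### 2.2 Obfuscation

**Charging for evaluations.** We place every piece of the obfuscated program behind a puzzle that costs one query to create and about $n$ to open. An adversary with $n^2$ queries opens only $O(n)$ pieces. We then need a program of length about $n$ that survives this many openings, and that can be evaluated by opening very few pieces.

**Spreading the evaluations.** Think of the program as a layered network of tamper-proof tokens, with about $n$ tokens per layer. Tokens that can be reused without limit are known to give obfuscation [GISVW10]. We can only afford tokens that stay secure for $O(\lambda)$ different states, so the adversary must be unable to steer many evaluations through one token.

The evaluator enters its input one bit at a time, as in [AJ15, BV15]. After each bit, the current token sends it to a fresh random address. A token cannot store keys for all possible destinations, so the evaluator travels there one address bit at a time. This is Valiant's randomized routing [Val82], and it keeps the load on every token below $O(\lambda)$.

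**Building a token.** We make many copies of the token's circuit, indexed by short fingerprints of the state. Among a few states, some fingerprint takes distinct values on all of them, and the copies belonging to that fingerprint are each used only once. Similar combinatorial reductions underlie bounded-collusion encryption [FN93, GVW12].

We use this fact twice. Credentials for the next state require the approval of every fingerprint, which prevents forgery. The token's secrets are shared among all the fingerprints, which keeps them private. The first construction uses Yao's garbling [Yao86], and the second uses a multiplication gadget in the style of [ISW03].

**Reading the table.** The table must be spread over the tokens. If entry $a$ were stored at token $a$, the adversary could choose many inputs that read $a$ and overload that token. Instead we store a low-degree extension of the table, and recover entry $a$ from the other points on a random line through $a$ [BF90, Lip91]. The direction is chosen by a token once the input is fixed. Every address visited is then uniform, whichever entry is wanted.

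## A Obfuscator

### A.1 Definitions

The obfuscator translates $\Pi$ into a token machine, then into a lookup machine, then into a rule system, which it encrypts. Each of the three models has a game describing what an adversary may do. Set
$$r=2\lambda,\qquad N=60\lambda n .$$

Both kinds of machine have a public start state and proceed through a fixed sequence of layers. At each step the evaluator supplies a bit $b$, which the step may ignore. States in different layers are regarded as different.

**Token machines.** Each state contains an address $\alpha\in\{0,1\}^u$. A *token* is a pair $(t,\alpha)$ of a layer and an address, and it holds a secret string $\Theta_{t,\alpha}$. A state $s$ at this token steps to $\delta_t(s,b,\Theta_{t,\alpha})$, where $\delta_t$ is a public circuit. A step changes at most one address bit, in a position depending only on $t$.

In the *token game*, only the start state is initially *active*. In one move, the adversary picks an active state and a bit $b$. She is shown the successor, which becomes active. The game *overloads*, and stops, as soon as some token has more than $r$ active states.

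**Lookup machines.** Each state names a *cell* of its layer. A cell $c$ holds one secret bit $\mathrm{bit}(c)$ and has a public list of successor cells. A state $s$ in $c$ steps to $\delta'_t(s,b,\mathrm{bit}(c))$, where $\delta'_t$ is a public circuit. If $s$ is reachable, the new state lies in a successor cell of $c$.

In the *lookup game*, again only the start state is initially active. In one move, the adversary *opens* a cell containing an active state and learns its bit. Whenever an open cell contains an active state, both successors of that state become active. The game overloads, and stops, as soon as some cell has more than $2r$ active states.

**Rule systems.** A rule system has a set of *atoms*, some of them publicly marked as initial, and a set of *rules*. Each rule has a public set of atoms as premises, and one atom, possibly secret, as its conclusion.

In the *rule game*, the adversary begins by holding the initial atoms. In one move, she opens a rule whose premises she holds. She learns its conclusion and holds it from then on.

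**Fingerprints.** For strings of length $w$, fix a prime $p$ with $2r^2w<p\le4r^2w$. For $x\in\{0,1\}^w$ and $j\in\mathbb F_p$, let
$$f_x(j)=\sum_{k=1}^w x_kj^{k-1}\in\mathbb F_p .$$
We say that $j$ *separates* a set of strings if their values $f_x(j)$ are distinct.

**Lemma 4.** *Every set of at most $2r$ strings of length $w$ is separated by some $j$.*

*Proof.* There are fewer than $2r^2$ pairs, and each pair agrees on fewer than $w$ values of $j$. ∎

### A.2 The Token Machine

#### A.2.1 Outline

The machine gives each prefix of the input a random label, which determines where that prefix is processed. Once the input is complete, it reads the table along random lines, carrying the partial sums under one-time pads.

#### A.2.2 Procedure

Let $m=\lceil\sqrt{\log n/\log\log n}\,\rceil$. Choose a field $\mathbb F$ of characteristic two and a set $I\subseteq\mathbb F$ with
$$|I|=\lceil N^{1/m}\rceil,\qquad m|I|<|\mathbb F|\le2m|I| .$$
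Addresses are elements of $\mathbb F^m$, written with $u=m\log_2|\mathbb F|$ bits. Their number $U=2^u$ satisfies $N\le U\le(4m)^mN$. Hence both $U/N$ and $|\mathbb F|$ are $2^{O(\sqrt{\log n\log\log n})}$.

Identify $[n]$ with a subset of $I^m$, and extend $G$ by zero to $I^m$. Let $P:\mathbb F^m\to\mathbb F^v$ be the polynomial map of individual degrees less than $|I|$ that agrees with $G$ on $I^m$. Its total degree is at most $m(|I|-1)\le|\mathbb F|-2$.

Besides its address $\alpha$, a state contains an input prefix $z$, a *label* $(\gamma,d_1,\dots,d_D)\in(\mathbb F^m)^{D+1}$, a masked accumulator, and an output field. At the start, $z$ is empty and everything else is zero.

To *walk to* an address $\beta$ is to take $u$ steps, the $i$th of which overwrites the $i$th bit of $\alpha$ with that of $\beta$. The machine runs as follows, with an accumulator $y=(y_1,\dots,y_D)\in(\mathbb F^v)^D$ that is initially zero.

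1. **Input.** Repeat $L$ times. At the current token $(t,\alpha)$, append the evaluator's bit to $z$ and replace the label by $\mathrm{lab}_{t,\alpha}(z)$. Then walk to $\gamma$.
2. **Table.** For each $j\in[D]$ and each $\omega\in\mathbb F\setminus\{0\}$, walk to $a_j(z)+\omega d_j$, add $P(\alpha)$ to $y_j$ in one step, and walk back to $\gamma$.
3. **Output.** In one step, write $C(z,y_1,\dots,y_D)$ in the output field.

The accumulator is never stored in the clear. A state at token $(t,\alpha)$ produced in phase 2 or 3 stores $y+\mathrm{pad}_{t,\alpha}(z)$. Each step removes the old pad, if there is one, and applies the new one.

All the functions $\mathrm{lab}_{t,\alpha}$ and $\mathrm{pad}_{t,\alpha}$ are drawn independently from $2r$-wise independent families with uniform values. For instance, we may truncate random polynomials of degree less than $2r$ over a large enough binary field.

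The secret $\Theta_{t,\alpha}$ consists of $\mathrm{lab}_{t,\alpha}$, $\mathrm{pad}_{t,\alpha}$, the pad functions of the at most two possible next tokens, the value $P(\alpha)$, and a description of $C$. Using a universal circuit for $C$, each $\delta_t$ depends only on the shape and has size $\mathrm{poly}(S,\lambda)$. The number of layers is $\tau=O((L+D|\mathbb F|)u)$.

### A.3 The Lookup Machine

#### A.3.1 Outline

We replace each token by a small table of bits. The entries read on a given state determine its successor. For up to $r$ states, they reveal nothing else about the token's secret.

#### A.3.2 Procedure

Fix a token with secret $\Theta$. Write $x=(s,b)$ for the public input to $\delta_t$, and let $\sigma_j=f_x(j)$. Indices $i,j$ and fingerprint values range over $\mathbb F_p$. We take $\delta_t$ to consist of two-input NAND gates, whose outputs are distinct gates that feed no other gate.

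Each wire $e$ has secret masks $\mu_{e,i}(\sigma)$. On input $x$, the evaluator learns a bit $\hat e$ such that
$$\text{value of }e=\hat e\oplus\bigoplus_i\mu_{e,i}(\sigma_i).\tag{1}$$
The masks are chosen as follows, independently for each token.

- If $e$ carries a bit of $x$, its masks are zero and $\hat e$ is that bit.
- If $e$ carries a bit of $\Theta$, choose a random XOR-sharing $(\theta_{e,i})_i$ of that bit. Set $\mu_{e,i}(\sigma)=\theta_{e,i}$ and $\hat e=0$.
- For a gate $g$, choose uniform bits $A_{g,i,j}(\sigma)$ and $B_{g,i,j}(\sigma)$ for all $i,j,\sigma$. Set
$$\mu_{g,i}(\sigma)=\bigoplus_j\big(A_{g,i,j}(\sigma)\oplus B_{g,j,i}(\sigma)\big).$$

Define $V_{e,0}=\mu_{e,0}(\sigma_0)\oplus\hat e$, and $V_{e,i}=\mu_{e,i}(\sigma_i)$ for $i\ne0$. For each gate $g$ with inputs $e,e'$, and each $i,j$, the table has entries
$$Y_{g,i,j}(\sigma_i,\sigma_j,\hat e,\hat e')=V_{e,i}V_{e',j}\oplus A_{g,i,j}(\sigma_i)\oplus B_{g,i,j}(\sigma_j),$$
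one for each value of the four arguments. For each output gate $g$, it also has the entries $Z_{g,i}(\sigma)=\mu_{g,i}(\sigma)$.

The evaluator processes the gates in topological order. At $g$ it reads one $Y$ entry for each $(i,j)$ and sets
$$\hat g=1\oplus\bigoplus_{i,j}Y_{g,i,j}(\sigma_i,\sigma_j,\hat e,\hat e').$$
The terms $V_{e,i}V_{e',j}$ sum to the product of the two input values, and the other terms sum to $\bigoplus_i\mu_{g,i}(\sigma_i)$. So (1) holds for $g$. Finally, the evaluator reads the entries $Z_{g,i}(\sigma_i)$ and recovers the outputs from (1).

The lookup machine has one cell for every table entry, and an *entrance cell* holding a dummy bit for every token. At the entrance it appends $b$ to the token state $s$. It then reads the entries above one at a time, appending each to its state. After the last one, it replaces its state by the decoded successor, placed in the entrance cell of the next token.

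The number of cells per token, the length of a successor list, the length of a state, and the size of each $\delta'_t$ are all $\mathrm{poly}(S,\lambda)$.

### A.4 The Rule System

#### A.4.1 Outline

We give each state a set of atoms as its credentials. Credentials for a state let the evaluator read its cell and obtain credentials for its successors.

#### A.4.2 Procedure

Now let $w$ be the length of a state of the lookup machine, and let $p$ be the prime for this length. The *state atoms* of a cell $c$ are $\langle c,j,\sigma,k,\beta\rangle$, for $j,\sigma\in\mathbb F_p$, $k\in[w]$ and $\beta\in\{0,1\}$. For a state $s$ in $c$, let
$$\mathrm{Cred}(s)=\{\langle c,j,f_s(j),k,s_k\rangle: j\in\mathbb F_p,\ k\in[w]\}.$$
The initial atoms are the credentials of the start state.

For each cell $c$ in a non-final layer $t$, build a public circuit of two-input NAND gates. Its wires $1,\dots,w$ carry a state $s$, and its wire $w+1$ carries a bit $\eta$. It has an output gate $\mathrm{out}_a$ for each state atom $a$ of each successor cell. This gate is $1$ exactly when
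$$a\in\mathrm{Cred}(\delta'_t(s,0,\eta))\cup\mathrm{Cred}(\delta'_t(s,1,\eta)).$$

For each $(j,\sigma)$ we make a *copy* of this circuit, with atoms $\langle c,j,\sigma,e,\beta\rangle$ for every wire $e$ and bit $\beta$. For $e\in[w]$ these are the state atoms. We also add *vote* atoms $[c,j,a]$. The rules of $c$ are the following, for all values of the indices.

1. **Read.** From a state atom $\langle c,j,\sigma,k,\beta\rangle$, conclude $\langle c,j,\sigma,w+1,\mathrm{bit}(c)\rangle$.
2. **Gate.** For a gate $g$ with inputs $e,e'$, from $\langle c,j,\sigma,e,\beta\rangle$ and $\langle c,j,\sigma,e',\beta'\rangle$, conclude $\langle c,j,\sigma,g,1\oplus\beta\beta'\rangle$.
3. **Vote.** From $\langle c,j,\sigma,\mathrm{out}_a,1\rangle$, conclude $[c,j,a]$.
4. **Issue.** From the $p$ atoms $[c,j,a]$ with $j\in\mathbb F_p$, conclude $a$.

Only the Read rules have secret conclusions. Each cell has $\mathrm{poly}(S,\lambda)$ rules.

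### A.5 Final Output

Give each atom $a$ a uniform key $\kappa_a\in\{0,1\}^\lambda$, and each rule $R$ a uniform *lock* $\nu_R\in[n]$. Let
$$\mathrm{query}(R)=\big(\text{public name of }R,\ \text{keys of the premises of }R,\ \nu_R\big).$$
The obfuscator publishes the keys of the initial atoms. For each rule $R$, with conclusion $a$, it also publishes
$$\mathrm{ct}_R=H(\mathrm{query}(R))\oplus(0^\lambda,a,\kappa_a),$$
with all atom names padded to the same length.

An evaluator with keys for the premises of $R$ opens it by trying all $n$ locks and looking for the prefix $0^\lambda$.

$\mathrm{Eval}$ follows the run of the lookup machine on $z$. At a state $s$ it has the keys for $\mathrm{Cred}(s)$. It opens the rules needed to evaluate the copies $(j,f_s(j))$, learning the cell's bit on the way. It then opens the Vote and Issue rules for the credentials of the next state.

## B Analysis

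### B.1 The Token Machine

**Lemma 5.** *On input $z$, the token machine outputs $\Pi(z)$.*

*Proof.* We have $\sum_{\omega\in\mathbb F}\omega^k=0$ for $0\le k\le|\mathbb F|-2$. The restriction of $P$ to a line has degree at most $|\mathbb F|-2$, and the characteristic is two. Hence $\sum_{\omega\ne0}P(a+\omega d)=P(a)$ for all $a,d$, and phase 2 ends with $y_j=G[a_j(z)]$. ∎

Define the *ideal game* by changing the token game as follows. Every nonempty prefix receives an independent uniform label. Every masked accumulator is an independent uniform value. Outputs are obtained by calling $\Pi$.

**Lemma 6.** *The token game and the ideal game have the same distribution, up to and including the move on which they stop.*

*Proof.* A reachable state is determined by its layer and its prefix. Until the game stops, each $\mathrm{lab}_{t,\alpha}$ is evaluated on at most $2r$ arguments, and each $\mathrm{pad}_{t,\alpha}$ on at most $r+1\le2r$. A $2r$-wise independent function answers $2r$ adaptive queries exactly as a random function does, so we may replace all these functions by random ones.

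Each label, and the pad of each state, is then a separate uniform value. The outputs agree by Lemma 5. The remaining fields are public functions of the prefix and the labels. ∎

**Lemma 7.** *An adversary making at most $N$ moves overloads the ideal game with probability at most $2\tau U/\lambda!$.*

*Proof.* Write $(\gamma_z,d_{1,z},\dots,d_{D,z})$ for the label of a prefix $z$, and fix a layer.

Suppose first that the layer is in the input phase, with prefixes of length $k$. If $k\le1$, it has at most two states. Otherwise, the address of a prefix $zb$ takes a fixed set of bit positions from $\gamma_{zb}$ and the others from $\gamma_z$.

List the prefixes $z$ of length $k-1$ in the order in which their labels are revealed. There are at most $N$ of them. When the adversary chooses the move that reveals $z$, the labels of $z$, $z0$ and $z1$ are independent of everything she has seen. This remains true if we also condition on the labels of the children of all earlier prefixes in the list. So, for each fixed $b$, the addresses of the listed prefixes $zb$ form an initial part of a sequence of $N$ independent uniform addresses.

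Suppose next that the layer is in a later phase. The address of $z$ takes a fixed set of positions, possibly empty, from $a_j(z)+\omega d_{j,z}$, and the others from $\gamma_z$. Here $j$ and $\omega\ne0$ depend only on the layer. For each fixed $z$ this address is uniform. Listing the inputs in the order in which their labels are revealed again gives at most $N$ independent uniform addresses.

In either case, more than $2\lambda$ active states at one token would give $\lambda$ equal addresses in one of at most two such sequences. Since $N\le U$, this has probability at most
$$2U\binom N\lambda U^{-\lambda}\le\frac{2U}{\lambda!}.$$
A union bound over the layers completes the proof. ∎

### B.2 The Lookup Machine

**Lemma 8.** *Fix a token and its secret $\Theta$. The table entries read on up to $2r$ adaptively chosen inputs can be sampled online, exactly and efficiently, given only the inputs and the corresponding outputs of $\delta_t$.*

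*Proof.* First fix a sequence of at most $2r$ distinct inputs, and let $j^*$ separate them. Say that index $i$ *owns* the bits $\theta_{e,i}$, $A_{g,i,j}(\sigma)$ and $B_{g,j,i}(\sigma)$. The masks $\mu_{e,i}$ depend only on bits owned by $i$. Let $W$ be the collection of bits owned by indices other than $j^*$. It is uniform, whatever $\Theta$ is.

Condition on $W$, and expose the $Y$ entries gate by gate, for all the inputs at once. An entry $Y_{g,i,j}$ with $j^*\in\{i,j\}$ contains a term $A_{g,j^*,j}(\sigma_{j^*})$ or $B_{g,i,j^*}(\sigma_{j^*})$. This bit affects no entry of an earlier gate. Since $j^*$ separates the inputs, it affects no other entry read at $g$ either. These entries are therefore independent uniform bits, independent of $W$.

Every other $Y$ entry is a fixed function of $W$, the inputs, and entries read at earlier gates. So the joint distribution of the $Y$ entries read does not depend on $\Theta$.

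Now let $g$ be an output gate and $i\ne j^*$. Because $g$ feeds no gate, the fixed functions just mentioned do not involve the bits $A_{g,i,j^*}(\sigma)$. These bits are thus independent of all the $Y$ entries read and of the rest of $W$. Each $Z_{g,i}(\sigma)$ with $i\ne j^*$ contains its own such bit. Hence these $Z$ entries are independent and uniform given the $Y$ entries.

Each remaining entry $Z_{g,j^*}(\sigma_{j^*})$ is read on just one input, and is determined by (1) and that input's output. In other words, given the $Y$ entries, the $Z$ entries read are uniform subject to the equations (1) for the output gates. This description does not mention $j^*$.

The sampler therefore takes its $Y$ entries from a table built for the all-zero secret. On each new input, it keeps the $Z$ entries already chosen, and draws the new ones uniformly subject to the new equations. By Lemma 4, each new equation involves a new entry, and the equations for different output gates involve disjoint entries. Every solution of the old equations thus has the same positive number of extensions. So the sampled $Z$ entries are uniform among all solutions, as required.

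The real and sampled distributions agree on every fixed sequence of inputs. They therefore agree under adaptive choice, since the probability of a transcript can be computed from the sequence of inputs appearing in it. ∎

**Lemma 9.** *A lookup game of at most $Q$ moves can be simulated with at most $2rQ$ moves of the token game. Until the token game overloads, the simulation is exact and the lookup game does not overload.*

*Proof.* Whenever an open entrance cell contains an active state $s$, the simulator makes the token moves $(s,0)$ and $(s,1)$. It then uses Lemma 8 to sample every entry read on these two inputs. Given the secrets, the tables of different tokens are independent, so this sampling is exact. Any other cell that the adversary can open contains an active state, so its bit has already been sampled.

Every active state in an entrance cell is active in the token game. Every other active state of the lookup game is determined by its layer, an active state at the same token, and a bit $b$. So an entrance cell has at most $r$ active states, and every other cell has at most $2r$. Each opened entrance cell accounts for at most $2r$ token moves. ∎

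### B.3 The Rule System

**Lemma 10.** *A rule game of at most $Q$ moves can be simulated with at most $Q$ moves of the lookup game. The simulation is exact until the lookup game overloads.*

*Proof.* We maintain the invariant that every state atom held by the adversary belongs to $\mathrm{Cred}(s)$ for some active state $s$. This holds at the start.

Suppose she opens a rule of cell $c$. Its premises are state atoms of $c$, or were derived from such atoms. By the invariant, $c$ contains an active state. The simulator opens $c$ if it is not already open, and can then name the conclusion of the rule.

Only an Issue rule yields a state atom, say $a$. The cell $c$ has at most $2r$ active states, so some $j$ separates them. The adversary holds $[c,j,a]$, and therefore holds $\langle c,j,\sigma,\mathrm{out}_a,1\rangle$ for some $\sigma$. She must then hold a state atom of the copy $(j,\sigma)$. By the invariant and the choice of $j$, all the state atoms she holds in this copy come from a single active state $s$.

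By induction over the gates, every atom she holds in this copy gives the true value of its wire on input $(s,\mathrm{bit}(c))$. In particular $\mathrm{out}_a=1$, so $a$ is a credential of a successor of $s$. Both successors are active because $c$ is open, so the invariant is preserved. ∎

### B.4 The Final Output

**Lemma 11.** *The view of a $q$-query adversary given $\mathrm{Obf}^H(\Pi)$ can be simulated, within statistical distance $(q+1)2^{-\lambda}$, using at most $Q=14q/n+\lambda$ moves of the rule game.*

*Proof.* The strings $\mathrm{query}(R)$ are distinct. The real experiment is therefore unchanged if we choose the $\mathrm{ct}_R$ uniformly and define $H(\mathrm{query}(R))=\mathrm{ct}_R\oplus(0^\lambda,a,\kappa_a)$, where $a$ is the conclusion of $R$.

The simulator chooses uniform keys, locks and ciphertexts, and publishes the ciphertexts and initial keys. If a new query names a rule $R$ whose premises are all held, and equals $\mathrm{query}(R)$, it opens $R$ and answers as above. Other new queries receive uniform answers. Repeated queries are answered consistently.

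The two experiments agree until the adversary asks $\mathrm{query}(R)$ while some premise of $R$ is not held. In the simulation, her view is independent of the keys of atoms that are not held. So this happens with probability at most $q2^{-\lambda}$.

It remains to count the opened rules. Regard every query naming $R$ as a guess at $\nu_R$, and condition on which earlier guesses were right. A lock that has not been guessed is uniform over its untried values. At most $2q/n$ rules receive $n/2$ or more wrong guesses. A guess at any other unguessed lock succeeds with probability at most $2/n$.

The number of these early successes is dominated by $\mathrm{Bin}(q,2/n)$. For $k=12q/n+\lambda$, it is at least $k$ with probability at most $(2eq/(nk))^k\le2^{-\lambda}$. Outside this event, at most $Q$ rules are opened. The simulator aborts if it would need more. ∎

**Theorem 3 (Obfuscation, restated).** *$\mathrm{Obf}$ and $\mathrm{Eval}$ run in time $n\cdot2^{O(\sqrt{\log n\log\log n})}\mathrm{poly}(S,\lambda)$, or $n\cdot\mathrm{poly}(S,\lambda)$ if $D=0$, and err with probability $2^{-\Omega(\lambda)}$. Any adversary making $q\le n^2$ queries can be simulated with error $2^{-\Omega(\lambda)}$, in time $\mathrm{poly}(n)$, from the shape and $4\lambda(14q/n+\lambda)$ calls to $\Pi$.*

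*Proof.* There are $\tau U$ tokens, each giving $\mathrm{poly}(S,\lambda)$ rules. All values of $P$ can be computed in time $U\cdot\mathrm{poly}(|\mathbb F|,m,v)$ by extending $G$ one coordinate at a time. The evaluator opens $\tau\cdot\mathrm{poly}(S,\lambda)$ rules, with $n$ queries each. The running times now follow from the bounds on $U$, $|\mathbb F|$ and $\tau$. If $D=0$, no field is needed, and we take $u=\lceil\log_2N\rceil$.

By Lemma 5 and equation (1), the evaluator is correct unless a wrong lock produces the prefix $0^\lambda$. This has probability $\mathrm{poly}(n)2^{-\lambda}$.

For security, compose the simulators of Lemmas 11, 10 and 9, and then replace the token game by the ideal game using Lemma 6. Since $q\le n^2$, we have $Q\le15n$, so the ideal game receives at most $2rQ\le N$ moves. By Lemma 7, it overloads with probability $2^{-\Omega(\lambda)}$. Each move needs at most one call to $\Pi$, and $2rQ=4\lambda(14q/n+\lambda)$. Every stage runs in polynomial time and otherwise uses only the shape. ∎

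## C Key Exchange Protocol

### C.1 The Hash Function

We need a highly independent function that is computed by a few lookups at public addresses. Following Siegel [Sie04], we obtain one from an expander.

**Theorem 12 ([GUV09, Theorem 3.3]).** *Let $\Delta$ be a prime power, let $w,k,h$ be positive integers, and let $E$ be an irreducible polynomial of degree $w$ over $\mathbb F_\Delta$. For a polynomial $f$ of degree less than $w$ and $y\in\mathbb F_\Delta$, set*
$$\Gamma(f,y)=\big(y,\ f(y),\ (f^h\bmod E)(y),\ \dots,\ (f^{h^{k-1}}\bmod E)(y)\big)\in\mathbb F_\Delta^{k+1}.$$
*Then every set $X$ of at most $h^k$ such polynomials satisfies*
$$|\Gamma(X\times\mathbb F_\Delta)|\ge\big(\Delta-(w-1)(h-1)k\big)|X| .$$

Let $M=Kn+120\lambda n$. The arguments of our function are the tuples $(0,i,x)$ and $(1,x_2,\dots,x_K)$, with $2\le i\le K$ and $x,x_2,\dots,x_K\in[n]$. Encode them as distinct strings of $w=O(K\log n)$ bits, viewed as polynomials. Take
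$$k=\left\lceil\sqrt{\log n/\log(K\log n)}\right\rceil,\qquad h=\lceil M^{1/k}\rceil,$$
and let $\Delta$ be a power of two in $[2whk,4whk)$. For a uniformly random table $G:\mathbb F_\Delta^{k+1}\to\{0,1\}^\lambda$, define
$$\Phi(f)=\bigoplus_{y\in\mathbb F_\Delta}G[\Gamma(f,y)].$$

Write $\Lambda=2^{\sqrt{\log n\log(K\log n)}}$, so that $K\le\Lambda$. Then $\Delta=\Lambda^{O(1)}$, and the size $n'=\Delta^{k+1}$ of the table satisfies
$$n\le n'\le(8wk)^{k+1}M^{1+1/k}\le n\lambda\Lambda^{O(1)}.$$

**Lemma 13.** *Any $M$ values of $\Phi$ at distinct arguments are independent and uniform.*

*Proof.* Let $X$ be a nonempty set of at most $M$ arguments. Together they make $\Delta|X|$ lookups. By Theorem 12 these reach more than $\Delta|X|/2$ entries, so some entry is read exactly once. The XOR of $\Phi$ over $X$ is therefore a nonzero $\mathbb F_2$-linear form in the entries of $G$. Thus any $M$ of the forms defining $\Phi$ are linearly independent. ∎

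### C.2 Procedure

Split the oracle into two independent parts. The part $H$ is used by the obfuscator. The other part maps a pair $(i,s)$, with $s\in[n^2]$, to two $\lambda$-bit strings $\mathrm{tag}(i,s)$ and $\mathrm{mask}(i,s)$.

**Message of party 1.** Sample $G$, and publish an obfuscation, with parameter $n'$, of
$$\Pi(i,\pi,x_2,\dots,x_K)=\begin{cases}\Phi(1,x_2,\dots,x_K)&\text{if }\pi=\Phi(0,i,x_i),\\ \bot&\text{otherwise.}\end{cases}$$
Malformed inputs also give $\bot$. This is a table program with $D=2\Delta$ and size $\Lambda^{O(1)}\mathrm{poly}(\lambda)$.

In addition, for each $i\ge2$, choose distinct uniformly random points $s_{i,1},\dots,s_{i,n}\in[n^2]$. For each $x\in[n]$, publish
$$\mathrm{tag}(i,s_{i,x})\qquad\text{and}\qquad\mathrm{mask}(i,s_{i,x})\oplus\Phi(0,i,x).$$

**Message of party $i\ge2$.** Choose a uniformly random set $X_i\subseteq[n^2]$ of size $\lambda n$. Publish the values $\mathrm{tag}(i,s)$, for $s\in X_i$, in sorted order.

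**Key.** Let $x_i^*$ be the least $x$ for which $\mathrm{tag}(i,s_{i,x})$ appears in the message of party $i$. Everyone can compute these numbers, and everyone aborts if one of them does not exist.

Party 1 outputs $\Phi(1,x_2^*,\dots,x_K^*)$. Party $i$ uses the mask of its matching point to recover $\pi=\Phi(0,i,x_i^*)$, and evaluates the obfuscated program on $(i,\pi,x_2^*,\dots,x_K^*)$.

### C.3 Analysis

**Theorem 1 (Key exchange, restated).** *Each party runs in time $n\Lambda^{O(1)}\mathrm{poly}(\lambda)$. The keys agree except with probability $2^{-\Omega(\lambda)}$. An eavesdropper making $q$ queries has advantage $O(q/n^2)+2^{-\Omega(\lambda)}$.*

*Proof.* The running time follows from Theorem 3 and the bounds on $n'$ and $\Delta$.

The set $X_i$ misses all the points $s_{i,x}$ with probability at most $(1-\lambda/n)^n\le e^{-\lambda}$. Two distinct honest queries have the same tag with probability $2^{-\Omega(\lambda)}$ in total. Outside these events, $x_i^*$ is the least $x$ with $s_{i,x}\in X_i$, and the parties agree by Theorem 3.

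For security we may assume $q\le n^2$. At a cost of $2^{-\Omega(\lambda)}$, we condition on all the intersections being nonempty, and *define* $x_i^*$ to be the least $x$ with $s_{i,x}\in X_i$. Write $s_i^*=s_{i,x_i^*}$. The eavesdropper receives the messages and a challenge, which is either the key or a uniform string. We make four changes, each to both experiments.

**Simulating the obfuscation.** Replace the obfuscation and $H$ by the simulator of Theorem 3. For each fixed $G$, the rest of the experiment is an adversary making at most $q\le(n')^2$ queries to $H$. So this change costs $2^{-\Omega(\lambda)}$. The simulator makes at most $4\lambda(14q/n'+\lambda)\le60\lambda n$ calls to $\Pi$.

**Making $\Phi$ random.** The experiment now uses $G$ only through evaluations of $\Phi$. It makes $(K-1)n$ of them for the passwords, at most $120\lambda n$ for the calls to $\Pi$, and one for the key. The total is at most $M$. By Lemma 13, replacing $\Phi$ by a uniformly random function does not change the distribution.

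**Hiding the shared points.** Answer the eavesdropper's queries to the points $(i,s_i^*)$ with values independent of those used by the honest parties. This matters only if she queries one of these points.

To bound that probability, condition for every $i$ on $x_i^*$, on $X_i\setminus\{s_i^*\}$, and on the points $s_{i,x}$ with $x\ne x_i^*$. Then $s_i^*$ is uniform over the remaining points of $[n^2]$, of which there are at least $n^2-\lambda n-n\ge n^2/2$. In the changed experiment, the eavesdropper's view is independent of the $s_i^*$ under this conditioning. Each query names a single $i$, so the change costs at most $2q/n^2$.

**Rejecting the honest passwords.** The honest value of $\mathrm{mask}(i,s_i^*)$ now appears only as a one-time pad on $\Phi(0,i,x_i^*)$. This password therefore affects the view only through the equality tests in $\Pi$. Change $\Pi$ to return $\bot$ on $(i,\pi,x_2,\dots,x_K)$ whenever $x_i=x_i^*$. After the change, the simulator's calls are independent of these passwords. The change therefore costs at most $60\lambda n\,2^{-\lambda}$.

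In the resulting experiments, no call to $\Pi$ uses $\Phi(1,x_2^*,\dots,x_K^*)$. The key is thus uniform and independent of the messages and the oracle answers, and the two experiments are identical. Adding the costs for both experiments bounds the advantage by $4q/n^2+2^{-\Omega(\lambda)}$. ∎
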